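\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\bX}{\mathbf X}

\title{Asymptotic stability of shocks and composite waves of arbitrary amplitude in viscoelasticity with an arbitrary increasing stress}
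\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the viscoelastic system $v_t=u_x$, $u_t=\sigma(v)_x+\mu u_{xx}$ with $\sigma'>0$ and no assumption on the number or type of the inflection points of $\sigma$. We prove that every viscous shock profile, of any amplitude, is spectrally stable. We then prove that every non-degenerate Liu-admissible Riemann solution is asymptotically stable, up to shifts of its shocks, under small $H^1$ perturbations of a well-spread viscous wave pattern. Each characteristic field may carry any finite number of shocks, sonic shocks, rarefaction waves and contact waves, all of arbitrary strength. No zero-mass condition is needed.

The main new tool is a non-quadratic cone in $\mathbb C^3$ which the eigenvalue equations preserve, whatever the stress law.
\end{abstract}

\tableofcontents

\section{Introduction}

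\subsection{The viscoelastic system}

This paper concerns the large-time behavior of solutions of
\begin{equation}\label{eq}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t-\sigma(v)_x=\mu u_{xx},\qquad x\in\R,
\end{aligned}\right.
\end{equation}
which tend to constant states $(v_\pm,u_\pm)$ as $x\to\pm\infty$. Here $v$ is the strain, $u$ is the velocity and $\mu>0$ is a constant. This is the Kelvin--Voigt model of a bar. It is also the constant-viscosity case of the system that T.-P. Liu \cite{Liu88} derived for materials with fading memory. Our standing assumption is
\begin{equation}\label{sigma}
\sigma\in C^1,\qquad \sigma'\ \text{is positive and locally Lipschitz}.
\end{equation}
It is needed only near the range of the waves under study.

One expects solutions of \eqref{eq} to approach the Riemann solution of
\begin{equation}\label{inv}
v_t-u_x=0,\qquad u_t-\sigma(v)_x=0
\end{equation}
selected by the chord condition of Wendroff \cite{We} and Liu \cite{Liu74}. The problem is to justify this for a general stress and for waves that are not weak.

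\subsection{Wave propagation for convex and non-convex stress}

If $\sigma''$ has one sign, as in classical gas dynamics, each characteristic field carries a single wave. For the barotropic Navier--Stokes equations, stability of large shocks was proved for certain viscosity laws in \cite{MW,VY}; see \cite{MY26} for large perturbations. Kang, Vasseur and Wang \cite{KVW} combined a weak shock with a weak rarefaction wave by the weighted relative entropy method with shifts of \cite{KV}.

If $\sigma''$ changes sign, the energy identities for a shock lose their sign. Kawashima and Matsumura \cite{KM}, Nishihara \cite{Ni} and Matsumura and Mei \cite{MM} restored it by weights when $\sigma$ has one inflection point, under further restrictions on the shock or the stress. Mei and Nishihara \cite{MN} relaxed the assumptions on the stress for weak shocks. Mei and Yuan \cite{MY25} extended \cite{KM} to large non-sonic shocks and periodic perturbations; see also the large-amplitude result of Liu and Guo discussed in \cite{GHQX}. For a single non-sonic shock, the theory of Mascia and Zumbrun \cite{MZ} reduces nonlinear stability to a spectral condition. Barker, Lewicka and Zumbrun \cite{BLZ} examined this condition numerically for large viscoelastic shocks.

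Less is known about composite waves. For scalar equations, a rarefaction wave attached to a contact wave is treated in \cite{MYo}, and one attached to a sonic shock in \cite{HWZ1,KKS}. Our starting point is the paper of Guo, Hou, Qiu and Xu \cite{GHQX}. They consider \eqref{eq} with a stress that is concave, then linear, then convex, and prove the stability of a weak contact wave with an attached rarefaction wave. They leave open the two configurations that contain a shock. Recently Huang, Wang and Zhang \cite{HWZ2} treated a shock and a rarefaction wave of different families for $\sigma=v-v^3$, and posed the case $\sigma=v+v^3$ as a problem.

We know of no earlier stability theorem for shocks of arbitrary amplitude that leaves the sign changes of $\sigma''$ unrestricted.

\subsection{The materials covered}

Condition \eqref{sigma} says that the stiffness is positive. It allows hardening, softening, a linear elastic range, and any succession of these, such as an elastic range followed by a plateau and by densification. The waves of one family correspond to the pieces of a convex or concave envelope of $\sigma$. With several inflection points, one field can therefore carry a chain of rarefaction waves separated by shocks that are sonic on both sides. Neighboring waves in this chain touch for all time.

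\subsection{Many strong waves in one field: difficulties and new ideas}

\noindent\textbf{Informal statement of the results.} Under \eqref{sigma}, every viscous shock of \eqref{eq} is spectrally stable. Every non-degenerate Riemann solution, whatever the number and strength of its waves, attracts all solutions that start near a well-spread viscous version of it.

\medskip
There are three difficulties.
\begin{itemize}
\item \emph{The spectrum of a large shock.} The coefficient $\sigma'(V)$ of the linearized equations is an essentially arbitrary positive function. We treat it as a control and construct a cone that is invariant for every control (Lemma \ref{cone}). The use of complex cones to single out a dominant solution is in the spirit of Rugh \cite{Ru}.

\item \emph{From the spectrum to a nonlinear estimate.} Sonic profiles decay only algebraically, and they are attached to rarefaction waves. We use a weighted relative entropy with shifts, following \cite{KV,KVW}, together with Kanel's functional \cite{Ka}. We do not ask this entropy to decrease. Its dissipation is shown to be coercive after integration in time (Lemma \ref{time}), by passing from a frequency inequality to a time inequality as in the theory of dissipative systems \cite{Wi}.

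\item \emph{The contact between neighboring waves.} We glue the viscous layers to the inviscid solution at distance $t^{3/5}$. This preserves monotonicity, so the sign of the convex remainder exploited in \cite{MYo,GHQX} remains available (Lemma \ref{ansatz}).
\end{itemize}

Section \ref{s2} constructs the wave pattern and states the theorems. Section \ref{s3} proves spectral stability and Section \ref{s4} proves nonlinear stability. We write $\|\cdot\|$ for the $L^2(\R)$ norm and $\jp\xi=(1+\xi^2)^{1/2}$. After rescaling $x$ and $t$, we take $\mu=1$.

\section{The composite wave patterns and the main results}\label{s2}

\subsection{The Riemann solution of the inviscid system}

Write $U=(v,u)$. The following definition makes the word ``non-degenerate'' precise.

\begin{Def}\label{reg}
A self-similar weak solution $U^R(y)$, $y=x/t$, of \eqref{inv} is \emph{regular} if there are nonzero speeds $c_1<\dots<c_N$ with the following properties. It is constant for $y<c_1$ and for $y>c_N$. On each interval $(c_j,c_{j+1})$ it is constant or of type (R).
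\begin{itemize}
\item[(R)] \emph{Rarefaction wave.} We have $\sigma'(v^R(y))=y^2$ and $(u^R)'=-y(v^R)'$. Let $I$ be the closure of the range of $v^R$ on this interval. Then $\sigma|_I$ is $C^3$ with $\sigma''\ne0$, and $\sigma'$ is monotone on a neighborhood of $I$.
\end{itemize}
At each $c=c_j$, either the states $U^\pm=U^R(c\pm0)$ coincide, or they satisfy
\[
u^+-u^-=-c(v^+-v^-),\qquad \sigma(v^+)-\sigma(v^-)=c^2(v^+-v^-)
\]
and one of the following.
\begin{itemize}
\item[(C)] \emph{Contact wave.} We have $\sigma'\equiv c^2$ on the closed interval between $v^-$ and $v^+$, and $c(v^+-v^-)\sigma'$ is nondecreasing on a neighborhood of it.
\item[(S)] \emph{Shock.} The function $g(v)=\sigma(v)-\sigma(v^-)-c^2(v-v^-)$ has the sign of $c(v^+-v^-)$ strictly between $v^-$ and $v^+$. If an end state is \emph{sonic}, that is $\sigma'(v^\pm)=c^2$, then $\sigma$ is $C^2$ near it and $\sigma''(v^\pm)\neq0$.
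\end{itemize}
We denote by $\cS$ the set of indices $j$ of the shocks.
\end{Def}

The sign condition in (S) is the strict chord condition. If $\sigma\in C^3$ and the zeros of $\sigma''$ are isolated, a Wendroff--Liu solution has finitely many waves. It then fails to be regular only if one of its chords touches the graph of $\sigma$ between its end points, or if $\sigma''$ vanishes at a sonic end state or at a state of a rarefaction wave.

\subsection{Construction of the viscous wave pattern}

To each speed $c=c_j$ we attach an inner wave $U_j=(v_j,u_j)$. If $U^-=U^+$, it is this constant.

\subsubsection{The viscous shock.}
In case (S), the profile $\bar U=(V,\bar u)$ with limits $U^\pm$ solves
\begin{equation}\label{prof}
cV'=g(V),\qquad \bar u=u^--c(V-v^-),\qquad\text{so that}\quad cV''=(\sigma'(V)-c^2)V'.
\end{equation}
It is strictly monotone, and we fix one translate. At a non-sonic end, $V-v^\pm$, $V'$ and $V''$ decay exponentially. At a sonic end,
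\begin{equation}\label{tail}
V-v^\pm\sim-\frac{2c}{\sigma''(v^\pm)\,\xi},\qquad V'\sim\frac{2c}{\sigma''(v^\pm)\,\xi^2},\qquad V''=O(|\xi|^{-3}).
\end{equation}
Given a shift $X_j$, we put $\xi_j=x-c_jt-X_j$ and $U_j=\bar U_j(\xi_j)$.

\subsubsection{The viscous contact wave.}
In case (C) we use a linear diffusion wave, as in \cite{GHQX}:
\[
v_j=v^-+\frac{v^+-v^-}{\sqrt{2\pi}}\int_{-\infty}^{(x-ct)/\sqrt t}e^{-z^2/2}\,dz,\qquad u_j=u^--c(v_j-v^-)+\tfrac12\partial_xv_j .
\]
Since $(\partial_t+c\partial_x)v_j=\frac12\partial_x^2v_j$, we have
\begin{equation}\label{cont}
\partial_tv_j-\partial_xu_j=0,\qquad \partial_tu_j-\partial_x\sigma(v_j)-\partial_x^2u_j=-\tfrac14\partial_x^3v_j .
\end{equation}

\subsubsection{The composite wave.}
Let $\chi$ be smooth, even and nonincreasing on $[0,\infty)$, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $\chi_j=\chi((x-c_jt)/t^{3/5})$. For large $t$ these functions have disjoint supports. For $X=(X_j)_{j\in\cS}$ define
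\begin{equation}\label{hatU}
\hat U(x,t;X)=(\hat v,\hat u)=\sum_{j=1}^N\chi_jU_j+\Big(1-\sum_{j=1}^N\chi_j\Big)U^R(x/t).
\end{equation}
The subscript $t$ on $\hat U$ always denotes the derivative at fixed $X$. The error is
\[
H=(H_1,H_2)=\big(\hat v_t-\hat u_x,\ \hat u_t-\sigma(\hat v)_x-\hat u_{xx}\big).
\]
For a real number $\phi$, set
\[
\Pi=\sigma(\hat v+\phi)-\sigma(\hat v)-\sigma'(\hat v)\phi,\qquad \Delta=\sigma'(\hat v+\phi)-\sigma'(\hat v).
\]

\begin{Lem}\label{ansatz}
If $t$ is large, $|X_j|\le\sqrt t$ for $j\in\cS$, and $|\phi|$ is small, then
\begin{gather}
\|H\|_{L^1}\le Ct^{-4/5},\qquad \|H\|+\|\partial_xH_1\|\le Ct^{-1},\label{H}\\
\hat v_t\,\Pi+\hat v_x^2\Delta^2\le C\Big(t^{-7/5}+\sum_{j\in\cS}\jp{\xi_j}^{-4}\Big)\phi^2.\label{sign}
\end{gather}
\end{Lem}

\begin{proof}
We always have $|\Pi|+\Delta^2\le C\phi^2$. If $\varsigma=\pm1$ and $\varsigma\sigma'$ is nondecreasing between $\hat v$ and $\hat v+\phi$, then $\varsigma\Pi\ge\Delta^2/C$, because $\sigma'$ is Lipschitz.

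\emph{Step 1: the region where all $\chi_j$ vanish.} Only rarefaction waves contribute. There $H_1=0$, $H_2=O(t^{-2})$ and $\hat v_x=O(t^{-1})$, on a set of length $O(t)$. Also $\sigma''(\hat v)\hat v_t=-2x^2/t^3<0$, so $\hat v_t\Pi\le0$.

\emph{Step 2: the region $|x-c_jt|\le t^{3/5}$.} For a shock, $H=0$ and $\hat v_x^2\le C\jp{\xi_j}^{-4}$. The factor $\hat v_t=-cV'$ decays exponentially at a non-sonic end. Near a sonic end $\hat v_t\Pi\le0$, by \eqref{tail}.

For a contact wave, \eqref{H} follows from \eqref{cont}. With $\varsigma=\operatorname{sgn}(c(v^+-v^-))$ we have $\varsigma\hat v_t\le-\frac12|c||\hat v_x|$. Since $|\hat v_x|\le Ct^{-1/2}$, the left side of \eqref{sign} is nonpositive for large $t$.

\emph{Step 3: a region $t^{3/5}\le\pm(x-c_jt)\le2t^{3/5}$.} Let $(v^*,u^*)=U^\pm$ and $D_t=\partial_t+c\partial_x$. Write a state as $v=v^*+\rho$, $u=u^*-c\rho+\pi$. Both $U_j$ and $U^R$ satisfy
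\[
|\partial_x^iD_t^l\rho|\le Ct^{-\frac25-\frac{3i}5-l},\qquad |\partial_x^iD_t^l\pi|\le Ct^{-\frac45-\frac{3i}5-l}\qquad(i+l\le2,\ l\le1).
\]
For a rarefaction wave this follows from $d\pi/dy=(c-y)(v^R)'$. For a sonic tail it follows from \eqref{tail} and $\pi=0$. In these two cases $\sigma'(v^*)=c^2$. In every other case $\rho$, $\pi$ and these derivatives decay faster than any power of $t$. The bounds pass to $\hat U$, and
\[
H_1=D_t\rho-\pi_x,\qquad H_2=(D_t-\partial_x^2)(\pi-c\rho)-c\pi_x+(c^2-\sigma'(\hat v))\rho_x .
\]
Hence $H=O(t^{-7/5})$ and $\partial_xH_1=O(t^{-2})$ on a set of length $t^{3/5}$. This proves \eqref{H}.

Moreover $\hat v_x=O(t^{-1})$ and $\hat v_t=-c\hat v_x+O(t^{-7/5})$. For \eqref{sign} we may discard the rapidly decaying contributions. Suppose that a sonic tail or a rarefaction wave remains, and let $\varsigma$ be the sign of $\sigma''$ on it. Then $c\varsigma v_j$ and $c\varsigma v^R$ are nondecreasing in $x$. The first tends to $c\varsigma v^*$ away from $x=ct$, and the second tends to $c\varsigma v^*$ toward $x=ct$. Thus each term of
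\[
c\varsigma\hat v_x=c\varsigma\big[\chi_j\partial_xv_j+(1-\chi_j)\partial_xv^R+(v_j-v^R)\partial_x\chi_j\big]
\]
is nonnegative, and $-c\hat v_x\Pi\le0$.
\end{proof}

\subsection{Main results}

In the frame of a shock with speed $c$, the linearized operator is
\begin{equation}\label{L}
\cL(\phi,\psi)=\big(c\phi'+\psi',\ c\psi'+(k\phi+\psi')'\big),\qquad k=\sigma'(V).
\end{equation}
The first theorem uses nothing about $k$ except positivity and the existence of limits.

\begin{Thm}\label{spec}
Let $c\neq0$, and let $k$ be any continuous positive function on $\R$ with finite positive limits at $\pm\infty$. Let $\re\lambda\ge0$ and $\lambda\ne0$. If $w\in H^1_{loc}$, $w'\in L^2$ and $\cL w=\lambda w$, then $w=0$.

In particular, under \eqref{sigma} every viscous shock profile of \eqref{eq} is spectrally stable.
\end{Thm}

\begin{Thm}\label{mt}
Assume \eqref{sigma}, and let $U^R$ be a regular Riemann solution. There are positive constants $\varepsilon_0,T_0,C$ such that the following holds. If
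\[
t_0\ge T_0,\qquad \delta_0:=\|U_0-\hat U(\cdot,t_0;0)\|_{H^1}\le\varepsilon_0,
\]
then \eqref{eq} has a unique global strong solution $U$ with $U(\cdot,t_0)=U_0$. There are $C^1$ shifts $X_j(t)$, $j\in\cS$, with $X_j(t_0)=0$, such that $w=U-\hat U(\cdot,t;X(t))$ belongs to $C([t_0,\infty);H^1)$ and
\begin{equation}\label{est}
\sup_{t\ge t_0}\|w(t)\|^2+\int_{t_0}^\infty\Big(\|w_x\|^2+\sum_{j\in\cS}\dot X_j^2\Big)dt\le C\big(\delta_0^2+t_0^{-1/15}\big).
\end{equation}
Moreover,
\begin{equation}\label{conv}
\lim_{t\to\infty}\sup_{x\in\R}\big|U(x,t)-\hat U(x,t;X(t))\big|=0,\qquad \dot X_j(t)\to0,\qquad X_j(t)=o(\sqrt t).
\end{equation}
\end{Thm}

For a single shock, $\hat U-\bar U(x-ct-X)$ tends to zero in $H^1$, uniformly for $|X|\le\sqrt t$. This gives the following consequence.

\begin{Cor}
Let $\bar U$ be the profile of any shock satisfying \textup{(S)}, possibly sonic on one or both sides. If $\|U(\cdot,0)-\bar U\|_{H^1}$ is small, then the solution is global and $\sup_x|U(x,t)-\bar U(x-ct-X(t))|\to0$ for a shift $X(t)=o(\sqrt t)$.
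\end{Cor}

\begin{Rem}
Consider the stress of \cite{GHQX}: $\sigma\in C^1$, $\sigma=bv$ for $|v|\le a$, and $\sigma$ is $C^3$ with $v\sigma''>0$ on $|v|\ge a$. For $v_\pm\notin\{-a,a\}$, the three configurations listed there are regular, including the two that were left open. Indeed, a shock starting from $v_-<-a$ has $c^2>b$, so a sonic end state lies in $v>a$. Theorem \ref{mt} also covers $\sigma=v+v^3$, and $\sigma=v-v^3$ in its hyperbolic range, with shocks and rarefaction waves in both fields.
\end{Rem}

\begin{Rem}
The system is autonomous, so $t_0$ only measures how far the initial pattern is spread out. This assumption takes the place of the smallness of the waves. Because of it, Theorem \ref{mt} does not formally contain results for weak waves that start unspread. We make no claim about large perturbations, Riemann solutions that are not regular, or a strain-dependent viscosity.
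\end{Rem}

\begin{Rem}
The function $U(x/\mu,t_0+t/\mu)$ solves \eqref{eq} with viscosity $\mu$. By \eqref{conv}, it converges to $U^R(x/t)$ as $\mu\to0$, locally uniformly in $t>0$ away from the jumps. Thus every regular Riemann solution is a vanishing viscosity limit.
\end{Rem}

\section{The spectrum of a viscous shock}\label{s3}

This section proves Theorem \ref{spec}. Its notation is independent of the other sections.

Put $\tau=-c\xi$, $W=\phi$ and $Y=-\psi/c$, and rename $\lambda/c^2$ and $k/c^2$ as $\lambda$ and $k$. With $'=d/d\tau$, the equation $\cL w=\lambda w$ becomes
\begin{equation}\label{WY}
Y'=W'+\lambda W,\qquad \Sigma'=Y'+\lambda Y,\qquad \Sigma=kW+Y'.
\end{equation}
In terms of the two fluxes $A=Y-W$ and $B=\Sigma-Y$, this is
\begin{equation}\label{ode}
A'=\lambda W,\qquad B'=\lambda(A+W),\qquad W'=A+B+(1-k-\lambda)W.
\end{equation}
We write $\bX=(A,B,W)$.

\subsection{An invariant cone}

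Let $\lambda=\alpha+i\omega$. We consider two sets of frequencies, each with a parameter $\epsilon\le\frac12$:
\[
\Lambda_1=\{\lambda\ne0:\ \alpha\ge0,\ 0\le\omega\le2\},\quad\epsilon=\tfrac12;\qquad\quad
\Lambda_2=\{i\omega:\ \omega>2\},\quad\epsilon=\tfrac1\omega .
\]
Put $G=A+B$, $Z=B-A$, $\gamma=iW/\epsilon$ and $\beta=B-\gamma$. Recalling that $Y=A+W$, define
\begin{equation}\label{forms}
\begin{aligned}
f&=\epsilon^{-1}\re(\bar AB)=\frac{|G|^2-|Z|^2}{4\epsilon},&\quad Q&=3f+2\im(\bar G\gamma)+\tfrac12\re(\bar G\gamma)-2|Z||\gamma|,\\
h&=\epsilon^{-1}\re(\bar YB)=f+\im(\bar B\gamma),& J&=3|Y|h+|B|^3-|\beta|^3 .
\end{aligned}
\end{equation}
Let
\[
\cK=\{f>0,\ Q>0\}\ \text{ if }\lambda\in\Lambda_1,\qquad \cK=\{f>0,\ Q>0,\ h>0,\ J>0\}\ \text{ if }\lambda\in\Lambda_2,
\]
and let $\cK^*$ be the closed set defined by the corresponding weak inequalities. The set $\cK$ is open, contains $(1,1,0)$, and is invariant under multiplication by nonzero complex numbers.

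The quantity $f$ is an energy flux, and it is not monotone along \eqref{ode}. The condition on $Q$ keeps it from reaching zero. At high frequency, the conditions on $h$ and $J$ in turn protect $Q$.

\begin{Lem}\label{cone}
Let $\lambda\in\Lambda_1\cup\Lambda_2$, and let $k\ge0$ be continuous. Suppose that a solution of \eqref{ode} lies in $\cK^*$ on $[\tau_0,\tau_1]$, where $\tau_0<\tau_1$, and that $f(\tau_0)>0$. Then $\bX(\tau_1)\in\cK$. In particular, $\cK$ is forward invariant.
\end{Lem}

The proof uses an elementary inequality, which we establish first.

\begin{Lem}\label{alg}
Let $p,q,\vartheta\in\R$, $\varrho\ge0$ and $0<\epsilon\le\frac12$. Put $f=\frac23p-\frac16q$ and
\begin{align*}
E&=p^2+q^2+p(\sin\vartheta-\tfrac34)+q\cos\vartheta+\tfrac14\varrho(3-\cos\vartheta)+\epsilon(1+f),\\
D&=1-\tfrac29p-\tfrac79q-\tfrac23\varrho(1+\cos\vartheta)-\varrho\sin\vartheta-\tfrac3{16}\big|\varrho+2\epsilon-p+iq-\varrho e^{i\vartheta}\big|^2 .
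\end{align*}
Assume that $f\ge0$ and $p^2+q^2-2\varrho p=4\epsilon f$. If $\epsilon=\frac12$ or $D\le0$, then $E>0$.
\end{Lem}

\begin{proof}
If $\varrho\ge2$, then $E\ge z^2-\frac74z+1>0$, where $z=(p^2+q^2)^{1/2}$. For $\varrho\le2$ consider
\[
S=E+m(p^2+q^2-2\varrho p-4\epsilon f)+\nu D,\qquad \nu\ge0 .
\]
We divide the rectangle $0\le\varrho\le2$, $0\le\epsilon\le\frac12$ into the two triangles and the quadrilateral whose vertices appear in the table below. On each piece we use the listed pair $(\nu,m)$, and we show that $S>0$ for \emph{all} real $p,q,\vartheta$. This proves the lemma, because the edge $\epsilon=\frac12$ lies in the piece with $\nu=0$.

For fixed $p,q,\vartheta$, the function $S$ is concave in $(\varrho,\epsilon)$. So it suffices to check the vertices. Put $j=\frac3{16}\nu$, $n=1+m-j>0$, $y=\varrho+2\epsilon$ and
\begin{align*}
V_1&=\tfrac34+\tfrac29\nu+2m\varrho+\tfrac23(4m-1)\epsilon-2jy,& V_2&=\tfrac79\nu-\tfrac16(4m-1)\epsilon,\\
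S_0&=\nu+(\tfrac34-\tfrac23\nu)\varrho+\epsilon-j(y^2+\varrho^2),& S_1&=\varrho(\tfrac14+\tfrac23\nu-2jy).
\end{align*}
Then
\begin{align*}
S={}&n(p^2+q^2)+p(\sin\vartheta-2j\varrho\cos\vartheta-V_1)+q(\cos\vartheta+2j\varrho\sin\vartheta-V_2)\\
&+S_0-S_1\cos\vartheta-\nu\varrho\sin\vartheta .
\end{align*}
Completing the squares gives $4n\min_{p,q}S=b_0+b_1\cos\vartheta+b_2\sin\vartheta$, where
\begin{gather*}
b_0=4nS_0-1-4j^2\varrho^2-V_1^2-V_2^2,\\
b_1=2V_2-4j\varrho V_1-4nS_1,\qquad b_2=2V_1+4j\varrho V_2-4n\nu\varrho .
\end{gather*}
At the vertices the $b_i$ are rational numbers. Rounded to three decimals, they are:
\[
\begin{array}{c|c|rrr|c}
(\nu,m)&(\varrho,\epsilon)&b_0&b_1&b_2&(b_1^2+b_2^2)^{1/2}\\\hline
(1,\,1/2)&(0,0)&2.700&1.556&1.944&2.490\\
&(3/5,0)&1.333&-1.229&-0.106&1.234\\
&(0,1/2)&4.542&1.389&1.861&2.322\\\hline
(2/5,\,-1/4)&(3/5,0)&0.411&-0.150&0.306&0.340\\
&(1,0)&0.825&-0.424&-0.609&0.742\\
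&(0,1/2)&0.999&0.956&0.044&0.957\\\hline
(0,\,-1/4)&(1,0)&1.188&-0.750&0.500&0.901\\
&(2,0)&3.438&-1.500&-0.500&1.581\\
&(2,1/2)&4.132&-1.167&-1.833&2.173\\
&(0,1/2)&0.465&0.333&0.167&0.373
\end{array}
\]
In every row, $b_0$ exceeds $(b_1^2+b_2^2)^{1/2}$ by more than $0.04$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cone}]
A nonnegative function cannot have a positive left derivative at one of its zeros. We use this repeatedly.

\emph{Step 1: $f>0$.} First, $G\ne0$ on $[\tau_0,\tau_1]$. Indeed, at a zero of $G$ we would have $\tau>\tau_0$, $A=B=0$ and $W\neq0$. Then $Q=0$, $Z'=0$, $f'=0$ and $G'=2\lambda W$. This gives $Q'=\epsilon(4\alpha+\omega)|\gamma|^2>0$, which is impossible.

Hence $|G|-|Z|\le Cf$ on this interval, and $Q\ge0$ yields
\[
\im(\bar G\gamma)+\tfrac14\re(\bar G\gamma)\ge|G||\gamma|-Cf.
\]
So the real and imaginary parts of $\bar G\gamma$ are both at least $-Cf$. By \eqref{ode},
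\begin{equation}\label{fprime}
f'=\omega\re(\bar G\gamma)+\alpha\im(\bar G\gamma)+\alpha\epsilon^{-1}|A|^2\ge-Cf .
\end{equation}
Therefore $f(\tau_1)>0$. From now on, all quantities are evaluated at $\tau_1$.

In Steps 2--4 we take $\lambda=i/\epsilon$ and denote $\epsilon\,d/d\tau$ by a dot. Then
\begin{equation}\label{dots}
\begin{aligned}
\dot G&=iA+2\epsilon\gamma,&\dot Z&=iA,&\dot\gamma&=i(G-\gamma)+\epsilon(1-k)\gamma,\\
\dot B&=iY,&\dot\beta&=-i\beta+\epsilon k\gamma,&\dot Y&=\epsilon(Y+B)+i\epsilon^2k\gamma,
\end{aligned}
\end{equation}
and consequently
\begin{equation}\label{hdot}
\dot h=|B|^2+\epsilon h+\epsilon k(f-h).
\end{equation}

\emph{Step 2: $h>0$ for $\lambda\in\Lambda_2$.} Since $f>0$, we have $B\ne0$. So $h=0$ would give $\dot h>0$.

\emph{Step 3: $J>0$ for $\lambda\in\Lambda_2$.} Suppose that $J=0$. Put $r=|B|$ and $s=|\beta|$. Since $h>0$, we have $Y\ne0$ and $s>r>0$. By \eqref{dots},
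\[
|Y|^{\displaystyle\cdot}>-\epsilon^2k|\gamma|,\qquad \dot r\ge-|Y|,\qquad -s\dot s=-\epsilon k\re(\bar\beta\gamma)=\tfrac12\epsilon k(s^2-r^2+|\gamma|^2).
\]
Together with \eqref{hdot}, these give
\[
\tfrac13\dot J>\epsilon k\Big[|Y|(f-h)-\epsilon h|\gamma|+\tfrac12s(s^2-r^2+|\gamma|^2)\Big].
\]
Now $\frac12s(s^2-r^2)\ge\frac13(s^3-r^3)=|Y|h$. Also, by \eqref{forms} and $f>0$,
\[
|Y|f\ge\frac{\epsilon h}{r}f\ge\frac{\epsilon h}r(h-r|\gamma|).
\]
The bracket is therefore at least
\[
\frac\epsilon r(h-r|\gamma|)^2+(\tfrac12-\epsilon)r|\gamma|^2\ge0 .
\]
Thus $\dot J>0$, a contradiction.

\emph{Step 4: $Q>0$ for $\lambda\in\Lambda_2$ and for $\lambda=2i$.} Suppose that $Q=0$. Then $\gamma\ne0$, because $f>0$. After multiplying the solution by a constant, we may assume
\[
\gamma=i,\qquad Z=\varrho e^{i\vartheta},\qquad G=\varrho-p+iq .
\]
If $\varrho=0$, choose $\vartheta$ so that the left derivative of $|Z|$ is still $\re(e^{-i\vartheta}Z')$. The equation $Q=0$ and the definition of $f$ read
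\[
f=\tfrac23p-\tfrac16q,\qquad p^2+q^2-2\varrho p=4\epsilon f .
\]
By \eqref{fprime}, \eqref{dots} and $2A=G-Z$,
\begin{align*}
\dot f&=q,&(\bar G\gamma)^{\displaystyle\cdot}&=\bar A+\bar G+2\epsilon+i|G|^2+\epsilon(1-k)\bar G\gamma,\\
|\gamma|^{\displaystyle\cdot}&=\varrho-p+\epsilon(1-k),&2|Z|^{\displaystyle\cdot}&=(\varrho-p)\sin\vartheta-q\cos\vartheta .
\end{align*}
Using $2|G|^2-2\varrho(\varrho-p)=p^2+q^2+4\epsilon f$ and $Q=0$, we obtain
\[
\dot Q=E+3\epsilon kf,
\]
with $E$ as in Lemma \ref{alg}. If $\lambda=2i$, that lemma gives $\dot Q>0$.

If $\lambda\in\Lambda_2$, we use $J\ge0$. For $s\ge r$ it gives
\[
h-\tfrac34(s^2-r^2)\ge\int_r^s\Big(\frac{z^2}{|Y|}-\frac32z\Big)dz\ge\int_0^{3|Y|/2}\Big(\frac{z^2}{|Y|}-\frac32z\Big)dz=-\tfrac9{16}|Y|^2 .
\]
For $s<r$ the resulting bound is trivial. Thus $s^2-r^2-\frac43h-\frac34|Y|^2\le0$. This is the inequality $D\le0$, because
\[
s^2-r^2=1-q-\varrho\sin\vartheta,\qquad h=\tfrac16(p-q)+\tfrac12\varrho(1+\cos\vartheta),\qquad 2Y=G-Z+2\epsilon .
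\]
Again Lemma \ref{alg} gives $\dot Q>0$, a contradiction.

\emph{Step 5: $Q>0$ for $\lambda\in\Lambda_1$.} Suppose that $Q=0$, and normalize as in Step 4, so that $W=\epsilon=\frac12$. With the point $\bX$ and the angle $\vartheta$ fixed, the expression for $Q'$ is an affine function of $(\alpha,\omega)$. It is positive at $\lambda=2i$, by the computation in Step 4. At $\lambda=0$ we have $A'=B'=0$ and $\gamma'=2iG+(1-k)\gamma$, so it equals
\[
4|G|^2-4\varrho(\varrho-p)-3(1-k)f=2(p^2+q^2)+(1+3k)f>0 .
\]
The coefficient of $\alpha$ is the derivative of $Q$ along $A'=\frac12$, $B'=A+\frac12$, $\gamma'=-\gamma$. Using $Q=0$ and $G=Z+2A$, we find that it equals
\[
6|A|^2+2+4\re A-\tfrac12\im A-2\re(e^{-i\vartheta}A)+\varrho(2+\cos\vartheta-\tfrac12\sin\vartheta).
\]
This is at least $6|A|^2-\frac{13}2|A|+2>0$. Hence $Q'>0$ throughout $\Lambda_1$, a contradiction.

We have shown that $\bX(\tau_1)\in\cK$. Forward invariance follows by taking $\tau_1$ to be a first exit time.
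\end{proof}

\subsection{Proof of Theorem \ref{spec}}

\emph{Step 1: behavior at infinity.} By assumption, $W'$ and $A'=\lambda W$ lie in $L^2$. So $G\in L^2$, by \eqref{ode}. Then $\lambda A=G'-2\lambda W\in H^{-1}$, and together with $A'\in L^2$ this gives $A\in H^1$. Hence $\bX\in H^1$.

The eigenvalues $r$ of the two limiting matrices of \eqref{ode} satisfy
\[
(k_\pm+\lambda+r)r^2=(\lambda+r)^2,\qquad k_\pm=k(\pm\infty).
\]
None is purely imaginary. Indeed $r\neq0$, since $\lambda\ne0$. If $r=i\kappa\neq0$, then $z=\lambda+i\kappa$ solves $z^2+\kappa^2z+k_\pm\kappa^2=0$, which forces $\re z<0$. For $k_\pm=\lambda=1$ the equation is $r^3+r^2-2r-1=0$, with one positive and two negative roots. By continuity, there is always exactly one root with $\re r>0$. Its eigenvector is
\[
\mathbf e_\pm=\big(\lambda/r,\ \lambda(\lambda+r)/r^2,\ 1\big).
\]
For this vector $A\ne0$, and $(B/A)^2=k_\pm+\lambda+r$ has positive real part. So $\re(\bar AB)\ne0$.

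The system therefore has exponential dichotomies on both half-lines \cite{Co}. We use three standard consequences.
\begin{itemize}
\item[(a)] The solutions that decay at $-\infty$ form a line. Their direction tends to that of $\mathbf e_-$ as $\tau\to-\infty$.
\item[(b)] Fix a vector outside the stable subspace of the limiting matrix at $-\infty$. The solution taking this value at $\tau=s$, suitably normalized, converges locally uniformly as $s\to-\infty$ to a nonzero solution from (a).
\item[(c)] Some solution $\tilde\bX$ is unbounded as $\tau\to+\infty$, with direction tending to that of $\mathbf e_+$.
\end{itemize}

\emph{Step 2: $\lambda\in\Lambda_1\cup\Lambda_2$.} Suppose that $\bX\ne0$. Since $\cK$ is open, the vector in (b) can be chosen in $\cK$. Lemma \ref{cone} then shows that $\bX(\tau)\in\cK^*$ for all $\tau$. By (a), $f\neq0$ near $-\infty$. A second application of the lemma gives $\bX(0)\in\cK$.

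Choose $z_0>0$ such that $\bX(0)+z\tilde\bX(0)\in\cK$ for all complex $|z|\le z_0$. By invariance, $A(\tau)+z\tilde A(\tau)\ne0$ for all these $z$ and all $\tau\ge0$. Hence $z_0|\tilde A|\le|A|\to0$ as $\tau\to+\infty$. This contradicts (c).

\emph{Step 3: large $|\lambda|$.} Let $0<k_0\le k\le k_1$, and normalize a nonzero solution by $\|W\|=1$. Take the Fourier transform of \eqref{WY}, with dual variable $\kappa$ and $z=\lambda+i\kappa$:
\[
\hat\Sigma=\widehat{kW}+z\hat W,\qquad -\kappa^2\hat\Sigma=z^2\hat W,\qquad\text{so}\quad\hat\Sigma=\frac z{z+\kappa^2}\widehat{kW}.
\]
Since $\re z\ge0$, we get $\|\Sigma\|\le k_1$ and $\|z\hat W\|\le2k_1$. Splitting the integral at $|\kappa|=|\lambda|/2$ gives
\[
k_0\le\re\int\bar W\Sigma\,d\tau\le\int|\hat W||\hat\Sigma|\,d\kappa\le\frac{16k_1^2}{|\lambda|^2}+\frac{4k_1^2}{|\lambda|}.
\]
So $|\lambda|$ is bounded in terms of $k_0$ and $k_1$.

\emph{Step 4: the remaining $\lambda$.} Replace $k$ by $1+s(k-1)$, $0\le s\le1$. Let $\Omega=\{\re\lambda\ge0,\ \im\lambda\ge2,\ |\lambda|\le R\}$ with $R$ large. By Step 1, the first-order operator $H^1\to L^2$ defined by \eqref{ode} is Fredholm of index zero for $\lambda\in\Omega$ \cite{Pa}. It is analytic in $\lambda$ and norm-continuous in $s$. By Steps 2 and 3, it is invertible on $\partial\Omega$ for every $s$.

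By the operator version of Rouch\'e's theorem \cite{GS}, the total multiplicity of the points of $\Omega$ where it is not invertible does not depend on $s$. For $s=0$ the coefficient matrix is constant and hyperbolic, so this number is zero. Complex conjugation covers $\im\lambda<0$. \qed

\section{Stability analysis}\label{s4}

\subsection{The linear estimate near one shock}

Fix a shock satisfying (S), with profile $\bar U=(V,\bar u)$, speed $c$ and $k=\sigma'(V)$. Choose $\ell\in C_c^\infty(\R)$ with $\int\ell V'=1$. For $w=(\phi,\psi)$ put
\[
d[w]=\int\big(\ell'(c\phi+\psi)-\ell\phi\big)d\xi,\qquad \cA w=\cL w+d[w]\,\bar U' .
\]
The number $d[w]$ will be the velocity of the shift. We have
\begin{equation}\label{ell}
\cL\bar U'=0,\qquad d[\bar U']=-1,\qquad \int\ell\,(\cA w)_1=-\int\ell\phi .
\end{equation}
Let $\cX=H^1\times L^2$, and let $\cH$ be the Hilbert space with squared norm
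\[
\cN(w)=\int\big(|w'|^2+\jp\xi^{-2}|w|^2\big)d\xi .
\]
Hardy's inequality gives
\begin{equation}\label{hardy}
\cN(w)\le C\big(\|w'\|^2+\|w\|^2_{L^2(-1,1)}\big).
\end{equation}

The terms $(0,(k\phi)')$ and $d[w]\bar U'$ are bounded operators on $\cX$. Without them, $w_t=\cA w$ consists of a heat equation for $\psi$ and transport equations for $\phi$ and $\phi'-\psi$. So $\cA$ generates a strongly continuous semigroup on $\cX$, and its orbits have $\psi\in L^2_{loc}([0,\infty);H^1)$.

Let $a\ge1$ be a smooth weight with $a'$ compactly supported, and let $0<\kappa\le\frac12$. The energy
\[
E(w)=\int\Big(\frac a2(k\phi^2+\psi^2)+\kappa\big(\tfrac12\phi'^2-\psi\phi'\big)\Big)d\xi
\]
is equivalent to $\|w\|_\cX^2$. Along the semigroup, integration by parts gives $\frac d{dt}E=-\cD$, where $\cD=\cD_a+\kappa\tilde\cD$ and
\begin{align*}
\cD_a(w)&=\int\Big(a\psi'^2+\tfrac12ack'\phi^2+a'(\cJ+\psi\psi')-d[w]\,aV'(k\phi-c\psi)\Big)d\xi,\\
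\tilde\cD(w)&=\int\Big(k\phi'^2-\psi'^2+k'\phi\phi'-d[w]\big(V''(\phi'-\psi)+cV'\phi'\big)\Big)d\xi,\\
\cJ&=\tfrac c2(k\phi^2+\psi^2)+k\phi\psi .
\end{align*}
These forms are bounded on $\cH$, since $k'$, $V'$ and $V''$ are $O(\jp\xi^{-2})$. For complex $w$ we put $\cD(w)=\cD(\re w)+\cD(\im w)$.

We first choose the weight so as to control the zero frequency.

\begin{Lem}\label{zero}
The space $\mathcal Z=\{w\in\cH:\cA w=0\}$ has finite dimension. There is a weight $a$ for which $\cD_a$ is positive definite on $\mathcal Z$.
\end{Lem}

\begin{proof}
By the symmetry $(x,u)\mapsto(-x,-u)$ we may take $c>0$. Then $k_+\le c^2\le k_-$, where $k_\pm=\sigma'(v^\pm)$. Let $w\in\mathcal Z$ be real and $d=d[w]$. Integrating $\cA w=0$ gives constants $b_1,b_2$ with
\begin{equation}\label{first}
c\phi+\psi=b_1-d(V-v^+),\qquad c\psi+k\phi+\psi'=b_2+cd(V-v^+).
\end{equation}
Put $r=cb_1-b_2-2cd(V-v^+)$. Eliminating $\psi$ and using \eqref{prof}, we get
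\begin{equation}\label{scalar}
c\phi'=(k-c^2)\phi+r-dV',\qquad\text{that is,}\quad c(\phi/V')'=r/V'-d .
\end{equation}
So $\mathcal Z$ has finite dimension.

We claim that $w$ has limits $w_\pm$ at $\pm\infty$ and that $w'\to0$. At a non-sonic end this holds because \eqref{scalar} is exponentially stable toward that end. At a sonic end we use \eqref{tail}. If $r$ had a nonzero limit, $\phi$ would grow linearly, contrary to $w\in\cH$. So $r=-2cd(V-v^\pm)$, and then $\phi\to2cd/\sigma''(v^\pm)$ and $\phi'\to0$. This proves the claim.

Let $\cJ_\pm(w)$ be the limits of $\cJ$. The identity
\[
2c\cJ=(c\psi+k\phi)^2+k(c^2-k)\phi^2
\]
shows that $\cJ_+\ge0$. Suppose that $\cJ_+(w)=0$ and $w\ne0$. Then $c\psi_++k_+\phi_+=0$ and $(c^2-k_+)\phi_+=0$, so $b_1=b_2=0$. If $d=0$, then $w$ is a multiple of $\bar U'$, and $w=0$ by \eqref{ell}. Hence $d\ne0$. With $\delta=v^--v^+$, the limits of \eqref{first} and \eqref{scalar} at $-\infty$ give
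\[
c\psi_-+k_-\phi_-=cd\delta,\qquad (k_--c^2)\phi_-=2cd\delta .
\]
Therefore $k_->c^2$, and
\[
2c\cJ_-(w)=(cd\delta)^2\Big(1-\frac{4k_-}{k_--c^2}\Big)<0 .
\]
By compactness of the unit sphere of $\mathcal Z$, the form $M\cJ_+-\cJ_-$ is positive definite for large $M$. So we can choose $M_\pm>0$ such that $\cD_1+M_+\cJ_+-M_-\cJ_-$ is positive definite, where $\cD_1$ is the form with weight $1$.

Take a smooth $a_0\ge1$ with $a_0(0)=1$ and $a_0=1+M_\pm$ for $\pm\xi\ge1$. For $a(\xi)=a_0(\xi/L)$, dominated convergence shows that $\cD_a\to\cD_1+M_+\cJ_+-M_-\cJ_-$ on $\mathcal Z$ as $L\to\infty$. A large $L$ gives the required weight.
\end{proof}

Let $a$ be this weight, or its product with a constant larger than $1$. For all sufficiently small $\kappa>0$, the form $\cD$ is positive definite on $\mathcal Z$. Fix such a $\kappa$, and write $I_R=(-R,R)$.

\begin{Lem}\label{freq}
There are $\nu,R>0$ such that, for all complex $w\in H^1$ and all $\re\lambda\ge0$,
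\[
\nu\cN(w)\le\cD(w)+R\|(\lambda-\cA)w\|^2_{H^{-1}(I_R)} .
\]
\end{Lem}

\begin{proof}
By \eqref{tail}, $ck'>0$ near a sonic end. So the negative part of $ck'$ decays exponentially. It follows that $\cD$ is the sum of the nonnegative form
\[
\int\Big((a-\kappa)|\psi'|^2+\kappa k|\phi'|^2+\tfrac12a(ck')_+|\phi|^2\Big)d\xi
\]
and a form that is sequentially weakly continuous on $\cH$. For the term $k'\phi\phi'$, we use here that multiplication by $\jp\xi^{-2}$ is compact from $\cH$ to $L^2$.

Suppose that the lemma fails with $\nu=1/n$ and $R=n$, for a pair $(w_n,\lambda_n)$ with $\cN(w_n)=1$. Then $\limsup\cD(w_n)\le0$. Since $\cD$ is bounded, $(\lambda_n-\cA)w_n\to0$ in distributions. Along a subsequence, $w_n\rightharpoonup w$ in $\cH$, and $\cD(w)\le0$.

If $w=0$, the decomposition of $\cD$ gives $\|w_n'\|\to0$. Then $\cN(w_n)\to0$ by \eqref{hardy}, which is false. So $w\ne0$. Since $\lambda_nw_n\to\cA w$ in distributions, $\lambda_n$ has a finite limit $\lambda$, and $\cA w=\lambda w$.

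The case $\lambda=0$ contradicts the positivity of $\cD$ on $\mathcal Z$. If $\lambda\ne0$, then $\tilde w=w-\lambda^{-1}d[w]\bar U'$ solves $\cL\tilde w=\lambda\tilde w$. By Theorem \ref{spec}, $w$ is a multiple of $\bar U'$. But \eqref{ell} gives $(\lambda+1)\int\ell\phi=0$. So $w=0$, a contradiction.
\end{proof}

\begin{Lem}\label{time}
Let $w\in C([t_0,T];H^1)$ be real, with $w_t\in L^2(t_0,T;L^2)$. Then, with $C$ independent of $t_0$ and $T$,
\[
\nu\int_{t_0}^T\cN(w)\,dt\le E(w(T))+\int_{t_0}^T\Big(\cD(w)+R\|w_t-\cA w\|^2_{H^{-1}(I_R)}\Big)dt+C\|w(t_0)\|_{H^1}^2 .
\]
\end{Lem}

\begin{proof}
Take $t_0=0$. Extend $w$ by $(1+t)_+w(0)$ for $t<0$, and by $e^{(t-T)\cA}w(T)$ for $t>T$. Let $\gamma_0$ be the larger of $0$ and the growth bound of the semigroup. For $\gamma>\gamma_0$, the energy identity shows that $e^{-\gamma t}w\in L^2(\R;H^1)$.

Apply Lemma \ref{freq} to the Fourier transform in time of $e^{-\gamma t}w$, with $\lambda=\gamma+i\omega$, and use Plancherel's theorem. Since $\cD=-\frac d{dt}E$ for $t>T$, we obtain
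\begin{align*}
\nu\int_0^Te^{-2\gamma t}\cN\,dt+2\gamma\int_T^\infty e^{-2\gamma t}E\,dt\le{}&\int_0^Te^{-2\gamma t}\Big(\cD+R\|w_t-\cA w\|^2_{H^{-1}(I_R)}\Big)dt\\
&+e^{-2\gamma T}E(w(T))+Ce^{2\gamma}\|w(0)\|^2_{H^1}.
\end{align*}
Suppose that $\gamma_0>0$. Taking $T=0$ and $\gamma\downarrow\gamma_0$, we find
\[
\int_0^\infty e^{-2\gamma_0t}\|e^{t\cA}w_0\|_\cX^2\,dt<\infty
\]
for $w_0\in H^1$. The same holds for all $w_0\in\cX$, because every orbit lies in $H^1$ at almost every time. By Datko's theorem \cite{Da}, a semigroup whose orbits are all square integrable has negative growth bound. Applied to $e^{t(\cA-\gamma_0)}$, this contradicts the definition of $\gamma_0$. Hence $\gamma_0=0$, and we let $\gamma\downarrow0$.
\end{proof}

\subsection{The a priori estimate}

The objects of the previous subsection now carry the index $j\in\cS$. Given a solution $U$ of \eqref{eq}, define the shifts by
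\begin{equation}\label{shift}
\dot X_j=d_j\big[U(\cdot+c_jt+X_j,t)-\bar U_j\big],\qquad X_j(t_0)=0 .
\end{equation}
The right side is Lipschitz in $X_j$. Put
\[
w=(\phi,\psi)=U-\hat U(\cdot,t;X(t)),\qquad P=\sigma(v)-\sigma(\hat v),\qquad M=(M_1,M_2)=\sum_{j\in\cS}\dot X_j\chi_j\bar U_j'(\xi_j).
\]
Then
\begin{equation}\label{pert}
\phi_t-\psi_x=M_1-H_1,\qquad \psi_t-P_x-\psi_{xx}=M_2-H_2 .
\end{equation}
Local existence and uniqueness are standard, in the class $w\in C([t_0,T];H^1)$, $\psi\in L^2(t_0,T;H^2)$. The solution continues as long as $\|w\|_{H^1}$ stays bounded. Set
\[
\cN_*(t)=\|w_x\|^2+\sum_{j\in\cS}\|\jp{\xi_j}^{-1}w\|^2 .
\]

\begin{Lem}\label{apriori}
There are $\varepsilon,T_0,C>0$ with the following property. Suppose that $t_0\ge T_0$, and that $\|w\|_\cX\le\varepsilon$ and $|X_j|\le\sqrt t$ on $[t_0,T]$. Then
\begin{equation}\label{ap}
\|w(T)\|_\cX^2+\int_{t_0}^T\Big(\cN_*+\sum_{j\in\cS}\dot X_j^2\Big)dt\le C\big(\delta_0^2+t_0^{-1/15}\big).
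\end{equation}
\end{Lem}

\begin{proof}
For large $T_0$, \eqref{shift} gives $|\dot X_j|\le C\varepsilon$ and $\dot X_j^2\le C\cN_*$. Also $|\phi|\le\varepsilon$.

\emph{Step 1: the weighted entropy.} Let $a_j$ be the weights of Lemma \ref{zero}, and put
\[
a(x,t)=\prod_{j\in\cS}a_j(\xi_j)\ge1 .
\]
For large $t$, near the $j$-th shock we have $a=m_ja_j(\xi_j)$ with a fixed constant $m_j\ge1$. We define $E_j$ and $\cD_j$ with the weight $m_ja_j$ and with a common $\kappa\le\min(\frac12,k_0)$. Here $k_0>0$ is a lower bound for $\sigma'$ on a neighborhood of the range of $\hat v$. We take $\kappa$ so small that Lemma \ref{time} holds for every shock. Put
\[
\eta=\tfrac12\psi^2+\int_{\hat v}^{v}\big(\sigma(z)-\sigma(\hat v)\big)dz,\qquad \cE=\int\Big(a\eta+\kappa\big(\tfrac12\phi_x^2-\psi\phi_x\big)\Big)dx .
\]
The integrand of $\cE$ is nonnegative, and $\cE$ is equivalent to $\|w\|_\cX^2$. From \eqref{pert},
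\begin{equation}\label{id}
\frac{d\cE}{dt}+\int\mathsf d\,dx=\mathsf r,
\end{equation}
where
\begin{align*}
\mathsf d={}&(a-\kappa)\psi_x^2+\kappa\sigma'(v)\phi_x^2+\kappa\Delta\hat v_x\phi_x-a\hat v_t\Pi-a_t\eta+a_x(P\psi+\psi\psi_x)\\
&-a\big(\sigma'(\hat v)\phi M_1+\psi M_2\big)-\kappa\big((\phi_x-\psi)\partial_xM_1-\phi_xM_2\big),\\
\mathsf r={}&-\int a(PH_1+\psi H_2)\,dx-\kappa\int(\phi_x\partial_xH_1+\psi_xH_1-\phi_xH_2)\,dx .
\end{align*}
Let $\theta\in(0,1)$ be a small number, to be fixed at the end. The constants $C$ and $c_*$ below do not depend on $\theta$, whereas $\varepsilon$ and $T_0$ do. By \eqref{H},
\begin{equation}\label{rest}
|\mathsf r|\le Ct^{-4/5}\|w\|^{1/2}\|w_x\|^{1/2}+Ct^{-1}\|w_x\|\le\theta\cN_*+C_\theta t^{-16/15}.
\end{equation}

\emph{Step 2: localization.} Choose $L\ge\theta^{-2}$ so large that $I_L$ contains the supports of all $\ell_j$ and $a_j'$, and all the intervals $I_R$ of Lemma \ref{time}. Since $\int d\xi/\jp\xi$ diverges, there is $\zeta\in C_c^\infty$ with
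\[
0\le\zeta\le1,\qquad \zeta=1\ \text{on }I_L,\qquad |\zeta'|\le\theta\jp\xi^{-1}.
\]
Take $T_0$ so large that, on the support of $\zeta_j:=\zeta(\xi_j)$, we have $\chi_j=1$ and $a=m_ja_j(\xi_j)$. Put
\[
\zeta_0^2=1-\sum_{j\in\cS}\zeta_j^2,\qquad w_j(\xi,t)=\zeta(\xi)\,w(\xi+c_jt+X_j,t).
\]
Then $\dot X_j=d_j[w_j]$ and $\cN(w_j)\le C\cN_*$. We claim that, for small $\varepsilon$,
\begin{equation}\label{loc}
\int\mathsf d\,dx\ge\sum_{j\in\cS}\cD_j(w_j)+c_*\|\zeta_0w_x\|^2-C\theta\cN_*-Ct^{-7/5},\qquad c_*>0 .
\end{equation}

Consider first $\int\zeta_0^2\,\mathsf d$. The derivatives of $a$ vanish where $\zeta_0\ne0$. We have
\[
\kappa|\Delta\hat v_x\phi_x|\le\tfrac12\kappa k_0\phi_x^2+a\hat v_x^2\Delta^2 .
\]
By \eqref{sign}, the terms without $M$ contribute at least $c_*\|\zeta_0w_x\|^2-CL^{-2}\cN_*-Ct^{-7/5}$. The terms with $M$ are bounded by
\begin{equation}\label{Mtail}
C\sum_{j\in\cS}|\dot X_j|\int_{|\xi_j|\ge L}\jp{\xi_j}^{-2}(|w|+|w_x|)\,dx\le CL^{-1/2}\cN_*\le C\theta\cN_* .
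\end{equation}

Consider next $\int\zeta_j^2\,\mathsf d$. Here $\hat v=V_j$, $\hat v_t=-c_jV_j'$ and $a_t=-(c_j+\dot X_j)a_x$. The part of $\mathsf d$ that is quadratic in $w$ is exactly the integrand of $\cD_j$. To estimate the rest, put
\[
o_\varepsilon(v)=\sup_{0<|z|\le\varepsilon}\Big|\frac{\sigma'(v+z)-\sigma'(v)}z-\sigma''(v)\Big| .
\]
This function is locally bounded and tends to zero for almost every $v$ as $\varepsilon\to0$. Moreover
\[
|\Delta-\sigma''(V_j)\phi|\le o_\varepsilon(V_j)|\phi|,\qquad |\Pi-\tfrac12\sigma''(V_j)\phi^2|\le o_\varepsilon(V_j)\phi^2 .
\]
On the support of $\zeta_j$ we have $|w|^2\le C_\theta\cN_*$. So the non-quadratic terms contribute at most
\[
C_\theta\big(\varepsilon+\|o_\varepsilon(V_j)\|_{L^2(\operatorname{supp}\zeta)}\big)\cN_* .
\]
Since $V_j'\neq0$, dominated convergence makes this at most $\theta\cN_*$ for small $\varepsilon$. In the quadratic part, replacing $\zeta_jw_x$ by $(\zeta_jw)_x$ costs $C\theta\cN_*$. Replacing $\zeta_j^2$ by $\zeta_j$ in the terms with $\dot X_j$ costs no more than \eqref{Mtail}. The resulting expression is $\cD_j(w_j)$, and \eqref{loc} follows.

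\emph{Step 3: closing the estimate.} Put $I=\int_{t_0}^T\cN_*\,dt$ and $b=\delta_0^2+t_0^{-1/15}$. By \eqref{id}, \eqref{rest} and \eqref{loc},
\begin{equation}\label{star}
\cE(T)+\int_{t_0}^T\Big(\sum_{j\in\cS}\cD_j(w_j)+c_*\|\zeta_0w_x\|^2\Big)dt\le C\theta I+C_\theta b .
\end{equation}
Since $|\cD_j(w_j)|\le C\cN_*$, this gives
\begin{equation}\label{crude}
\|w(T)\|^2_\cX\le CI+C_\theta b .
\end{equation}
To bound $I$ we use Lemma \ref{time}. On $I_R$, \eqref{pert} reads
\[
\partial_tw_j-\cA_jw_j=\partial_\xi\big(\dot X_jw_j+(0,\Pi)\big).
\]
The squared $H^{-1}(I_R)$ norm of the right side is at most $C\varepsilon^2\cN_*$. Take $\varepsilon\le\theta$. Since the integrand of $\cE$ is nonnegative,
\[
\sum_{j\in\cS}E_j(w_j(T))\le\cE(T)+C\theta\|w(T)\|_\cX^2 .
\]
We sum Lemma \ref{time} over $j$ and use \eqref{star}:
\[
\int_{t_0}^T\Big(\sum_{j\in\cS}\nu_j\cN(w_j)+c_*\|\zeta_0w_x\|^2\Big)dt\le C\theta\big(I+\|w(T)\|_\cX^2\big)+C_\theta b .
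\]
By \eqref{hardy} and the bound on $\zeta'$,
\[
\cN_*\le C\sum_{j\in\cS}\cN(w_j)+C\|\zeta_0w_x\|^2+C\theta^2\cN_* .
\]
With \eqref{crude}, we conclude that $I\le C\theta I+C_\theta b$. Fix $\theta$ so that $C\theta\le\frac12$. Then $I\le Cb$, and \eqref{ap} follows.
\end{proof}

\subsection{Proof of Theorem \ref{mt}}

Choose $\varepsilon_0$ small and $T_0$ large. As long as the hypotheses of Lemma \ref{apriori} hold, \eqref{ap} gives $\|w\|_\cX\le\varepsilon/2$ and
\[
|X_j(t)|\le\sqrt t\,\Big(\int_{t_0}^t\dot X_j^2\Big)^{1/2}\le\tfrac12\sqrt t .
\]
On the same time interval, \eqref{pert} and \eqref{H} yield
\begin{equation}\label{high}
\frac d{dt}\|w_x\|^2+\|\psi_{xx}\|^2\le C\big(\|\phi_x\|^2+\|P_x\|^2+\|M_2-H_2\|^2+\|\partial_x(M_1-H_1)\|^2\big)\le C .
\end{equation}
So $\|w\|_{H^1}$ cannot blow up in finite time. By continuity, the solution is global and \eqref{ap} holds for all $T$. This proves \eqref{est}.

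The function $\|w_x\|^2$ is integrable on $[t_0,\infty)$, and by \eqref{high} its derivative is bounded above. Hence it tends to zero, and
\[
\|w\|_{L^\infty}^2\le2\|w\|\,\|w_x\|\to0 .
\]
Finally, $|\dot X_j|\le C\|w\|_{L^\infty}\to0$, and $\dot X_j\in L^2(t_0,\infty)$ implies $X_j=o(\sqrt t)$. This proves \eqref{conv}. \qed

\end{document}
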